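\documentclass[journal,10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{bound}{Bound}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}\newcommand{\F}{\mathbb F}
\newcommand{\E}{{\rm E}}\newcommand{\p}{{\rm P}}

\begin{document}
\title{On the largest gap between the inner and outer bounds for 2-receiver discrete memoryless broadcast channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nair and Wang put the Nair--El Gamal outer bound for the two-receiver broadcast channel in a computable form and asked whether it agrees with Marton's inner bound. Both bounds have since been shown to be loose. We determine how loose they can be. For every channel, Marton's region contains the outer bound scaled by $3/4$.

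The constant is sharp at both ends. For each fixed $k$, the sum capacity can be arbitrarily close to $4/3$ times the $k$-letter Marton sum rate, and there is a single channel for which no finite $k$ attains capacity. In the other direction, we prove a new converse for a class of channels built from graphs without 4-cycles. On this class the Nair--El Gamal bound, and also the two-auxiliary-receiver bound of Gohari and Nair, can exceed the sum capacity by a factor arbitrarily close to $4/3$.
\end{abstract}

\section{Introduction}

The broadcast channel of Cover \cite{cov72} models one sender with several receivers. We consider two receivers and private messages.

{\em Definition:} A {\em broadcast channel} is a transition law $p(y,z|x)$ on finite alphabets, used without memory. A code of length $n$ maps independent uniform messages $M_1,M_2$ of rates $R_1,R_2$ to an input $X^n$. The first receiver estimates $M_1$ from $Y^n$, and the second estimates $M_2$ from $Z^n$. The {\em capacity region} $\cC$ is the closure of the set of rate pairs at which the error probability can be made to vanish.

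Rates are nonnegative, logarithms are to base 2, and $\bar\alpha=1-\alpha$. Auxiliary random variables are always independent of the outputs given the input. We compare the following two bounds.

\begin{bound}[Marton \cite{mar79}]\label{b:m}
The capacity region contains the union $\cM$, over $p(u,v,w,x)$, of the pairs with
\begin{align*}
R_1&\le I(U,W;Y),\qquad R_2\le I(V,W;Z),\\
R_1+R_2&\le\min\{I(W;Y),I(W;Z)\}+I(U;Y|W)+I(V;Z|W)-I(U;V|W).
\end{align*}
\end{bound}

Applying Bound \ref{b:m} to blocks of $k$ letters and dividing by $k$ gives a region $\cM_k$, with $\cM\subseteq\cM_k\subseteq\cC$.

\begin{bound}[Nair--El Gamal \cite{nae07}, in the form of Nair--Wang \cite{naw08}]\label{b:uv}
The capacity region lies in the union $\cR$, over $p(u,v,x)$, of the pairs with
\begin{align*}
R_1&\le I(U;Y),\qquad R_2\le I(V;Z),\\
R_1+R_2&\le\min\{I(U;Y)+I(X;Z|U),\ I(V;Z)+I(X;Y|V)\}.
\end{align*}
\end{bound}

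The main theorem of \cite{naw08} shows that the version of this bound with independent auxiliaries gives the same region $\cR$. Several later proposals also reduce to $\cR$ \cite{nai11}. Assuming a conjecture, \cite{naw08} showed that $\cM\ne\cR$, and left open which of the two bounds is at fault. The separation was proved in \cite{goa09,jon10}.

It is now known that both are. Geng, Gohari, Nair and Yu \cite{ggny14} found a channel with sum capacity $8/3$ on which Bound \ref{b:uv} allows $44/15$, a ratio of $11/10$. Gohari and Nair \cite{gn22} obtained tighter outer bounds using auxiliary receivers; see also \cite{gln26,gln2}. Huang, Liu and Liu \cite{hll26} showed, with computer assistance, that $\cM_2$ can be larger than $\cM$. The gap in their base example is of order $10^{-6}$ nats.

Write $SR$ for the largest sum rate in a region, and $\cR_{\rm aux}$ for the auxiliary receiver bound \cite[Theorem 8]{gn22}, restated as Bound \ref{b:aux} below. Our main result is this: {\em every channel satisfies $\frac34\cR\subseteq\cM$, and for every $k$,}
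\begin{equation}\label{eq:main}
\sup\frac{SR(\cC)}{SR(\cM_k)}=\sup\frac{SR(\cR)}{SR(\cC)}=\sup\frac{SR(\cR_{\rm aux})}{SR(\cC)}=\frac43,
\end{equation}
{\em where the suprema are over all channels of positive capacity.} No numerical computation is used.

Section \ref{se:gen} proves the inclusion. Section \ref{se:graph} introduces graph channels and obtains the first two suprema, together with a channel on which every $\cM_k$ is loose. Section \ref{se:aux} obtains the third.

\section{On comparing the bounds for a general channel}\label{se:gen}

For $a,b\ge0$ with $a+b>0$, put
\[
\alpha=\frac a{a+b},\qquad \gamma=\frac{ab}{a+b}=\bar\alpha a=\alpha b .
\]
Then $\gamma\le(a+b)/4$ and $\alpha a+\bar\alpha b=a+b-2\gamma$.

\begin{theorem}\label{th:gen}
If $(a,b)\in\cR$, then $\cM$ contains every pair with
\begin{equation}\label{eq:poly}
R_1\le a,\qquad R_2\le b,\qquad R_1+R_2\le a+b-\gamma .
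\end{equation}
In particular, $\frac34\cR\subseteq\cM$.
\end{theorem}

\begin{proof}
The idea is to use randomized time division \cite{hap79,nae07} between the two auxiliaries of the outer bound. Let $p(u,v,x)$ place $(a,b)$ in $\cR$, and let $\Theta$ be an independent bit with $\p(\Theta=1)=\bar\alpha$. Set
\[
(W^*,U^*,V^*)=\begin{cases}((1,U),\emptyset,X)&\text{if }\Theta=1,\\ ((0,V),X,\emptyset)&\text{if }\Theta=0.\end{cases}
\]
Then $I(U^*,W^*;Y)=\bar\alpha I(U;Y)+\alpha I(X;Y)\ge a$, and likewise $I(V^*,W^*;Z)\ge b$. Also $I(U^*;V^*|W^*)=0$. The two sum-rate expressions of Bound \ref{b:m} are therefore
\begin{align*}
\bar\alpha\,[I(U;Y)+I(X;Z|U)]+\alpha I(X;Y)&\ge a+\bar\alpha b,\\
\alpha\,[I(V;Z)+I(X;Y|V)]+\bar\alpha I(X;Z)&\ge b+\alpha a .
\end{align*}
Both right sides equal $a+b-\gamma$.
\end{proof}

Since $\cM\subseteq\cM_k\subseteq\cC\subseteq\cR_{\rm aux}\subseteq\cR$, each supremum in \eqref{eq:main} is at most $4/3$. The rest of the paper shows that the whole region \eqref{eq:poly} is asymptotically best possible. Taking $a=b\to\infty$ in Theorems \ref{th:in}--\ref{th:aux} will give \eqref{eq:main}.

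\section{Graph channels}\label{se:graph}

{\em Definition:} Fix integers $a,b\ge1$, finite vector spaces $\cA,\cB$ over $\F_2$, and a nonempty bipartite graph $E\subseteq\cA\times\cB$. The input of the {\em graph channel} is an edge $X=(A,B)\in E$. Its outputs are
\[
Y=(S,SA),\qquad Z=(T,TB),
\]
where $S:\cA\to\F_2^a$ and $T:\cB\to\F_2^b$ are independent uniformly random linear maps, drawn afresh at each use.

Here $I(X;Y)\le a$ and $I(X;Z)\le b$, so $\cR\subseteq[0,a]\times[0,b]$. We write $h(\cdot)$ for entropy conditioned on all the maps $S^n,T^n$.

\subsection{A reduction for $n$ letters}

The first lemma replaces arbitrary auxiliaries by partially erased copies of $A^n$ and $B^n$. Its first step is the collision estimate from the leftover hash lemma \cite{ill89}.

\begin{lemma}\label{le:red}
Given $p(u,v,x^n)$, there are sets $D_1,D_2\subseteq\{1,\dots,n\}$, functions of $(U,V,X^n)$, with the following property. Put
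\begin{align*}
\hat A&=(D_1,D_2,A_{D_1}),& \hat Y&=(D_1,D_2,(S_iA_i)_{i\in D_1}),\\
\hat B&=(D_1,D_2,B_{D_2}),& \hat Z&=(D_1,D_2,(T_iB_i)_{i\in D_2}),
\end{align*}
and $\Gamma=\bar\alpha h(\hat Y)+\alpha h(\hat Z)-I(\hat A;\hat B)$. Then
\begin{equation}\label{eq:red}
I(U;Y^n)+I(V;Z^n)-I(U;V)\le\alpha h(Y^n)+\bar\alpha h(Z^n)+\Gamma+8n .
\end{equation}
\end{lemma}

\begin{proof}
Fix $U=u$ and $A^n=w$. For a fixed set $D$, write $p(w_D|u)=\p(A_D=w_D|U=u)$. A sequence that agrees with $w$ exactly on $D$ produces the same outputs as $w$ with probability $2^{-a(n-|D|)}$. Hence
\[
\E\big[p(Y^n|S^n,u)\,\big|\,U=u,A^n=w\big]\le\sum_D p(w_D|u)2^{-a(n-|D|)} .
\]
Let $D_1=D_1(u,w)$ index the largest of these $2^n$ terms. Jensen's inequality gives
\[
h(Y^n|U)\ge\E[-\log p(A_{D_1}|U)]+a(n-\E|D_1|)-n .
\]
The numbers $2^{-n}p(w_D|u)$ form a distribution on the pairs $(D,w_D)$, so
\[
H(D_1,A_{D_1}|U)\le n+\E[-\log p(A_{D_1}|U)].
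\]
Define $D_2$ in the same way from $(V,B^n)$. Since $H(D_2)\le n$, we obtain
\[
h(Y^n|U)\ge H(\hat A|U)+a(n-\E|D_1|)-3n .
\]
Also $h(Y^n)\le h(\hat Y)+a(n-\E|D_1|)$. Subtracting,
\[
I(U;Y^n)\le h(\hat Y)-H(\hat A|U)+3n ,
\]
and similarly $I(V;Z^n)\le h(\hat Z)-H(\hat B|V)+3n$. Now use
\[
I(\hat A;\hat B)\le I(U;V)+H(\hat A|U)+H(\hat B|V)
\]
to bound the left side of \eqref{eq:red} by $h(\hat Y)+h(\hat Z)-I(\hat A;\hat B)+6n$. Finally, $h(\hat Y)\le h(Y^n)+2n$ and $h(\hat Z)\le h(Z^n)+2n$.
\end{proof}

\subsection{On evaluating Marton's inner bound}

\begin{theorem}\label{th:in}
For all integers $a,b,k\ge1$ there is a graph channel with $(a-1,b-1)\in\cC$ and
\[
SR(\cM_k)\le a+b-\gamma+6\log(a+b)+2\log k+22 .
\]
\end{theorem}

\begin{proof}
The idea is to send the same edge many times. Every repetition delivers new information, while the binning cost $I(A;B)$ is paid only once. We choose the graph so that $k$ letters are too few to recover this cost. Put
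\[
d=a+b,\qquad m=4kd^2,\qquad \kappa=2^{m-2},\qquad t=2md=8kd^3 .
\]

{\em The graph.} Take $\cA=\F_2^{ma}$ and $\cB=\F_2^{mb}$. We claim there is a graph with $|E|\ge2^{md-m+1}$ in which the number of edges between $\cA'\subseteq\cA$ and $\cB'\subseteq\cB$ satisfies
\begin{equation}\label{eq:sparse}
e(\cA',\cB')\le t(|\cA'|+|\cB'|)\quad\text{whenever }\min\{|\cA'|,|\cB'|\}\le\kappa .
\end{equation}
Include each pair independently with probability $1/\kappa$. Sets of sizes $i,j\ge1$ with $\min\{i,j\}\le\kappa$ span at most $i+j$ edges on average. By the Chernoff bound, they span $md(i+j)$ or more with probability at most $2^{-md(i+j)}$. There are at most $2^{(md-3)(i+j)}$ such pairs of sets. So \eqref{eq:sparse} holds, even with $t/2$ in place of $t$, except with probability at most $\sum_{i,j\ge1}8^{-i-j}=1/49$. By Chebyshev's inequality, $|E|$ is at least half its mean with probability more than $1/2$. This proves the claim. If $a=b$, we also add the reverse of every edge; then \eqref{eq:sparse} still holds and the channel is symmetric in the two receivers.

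{\em Achievability.} Send a uniform edge $(A,B)$ $m$ times. The maps $S_1,\dots,S_m$ form a uniform $ma\times ma$ matrix, whose kernel has expected size less than 2. Hence $H(A|Y^m)\le1$, and likewise $H(B|Z^m)\le1$. From $H(A,B)\ge md-m+1$ we get
\begin{gather*}
I(A;Y^m)\ge m(a-1),\qquad I(B;Z^m)\ge m(b-1),\\
I(A;Y^m)+I(B;Z^m)-I(A;B)\ge H(A,B)-2\ge m(d-2).
\end{gather*}
Thus $(a-1,b-1)\in\cM_m\subseteq\cC$.

{\em The $k$-letter bound.} We show that in Lemma \ref{le:red}, with $n=k$ and any $p(u,v,x^k)$,
\begin{equation}\label{eq:gam}
\Gamma\le k\,[\gamma+1+2\log(8t+1)] .
\end{equation}
We may assume $\Gamma>0$, and then $I(\hat A;\hat B)\le k(2\gamma+2)$.

Fix a coordinate $i$. Put $\mu_1(x)=\p(i\in D_1,A_i=x)$ and $\mu_2(y)=\p(i\in D_2,B_i=y)$. Call a vertex heavy if its mass exceeds $1/\kappa$, and let $E_i$ be the set of edges with a heavy endpoint. Each side has fewer than $\kappa$ heavy vertices. By \eqref{eq:sparse}, every subgraph of $E_i$ has at most $2t$ edges per vertex, and so has a vertex of degree at most $4t$. Removing such vertices one at a time, we assign each edge of $E_i$ to one of its endpoints, so that every vertex receives a list of at most $4t$ edges.

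Let $\pi_i$ be the probability that $i\in D_1\cap D_2$ and $(A_i,B_i)\in E\setminus E_i$. Under the product of the laws of $\hat A$ and $\hat B$, the corresponding event has probability
\[
\sum_{(x,y)\in E\setminus E_i}\mu_1(x)\mu_2(y)\le 2t/\kappa .
\]
Indeed, the sum is bilinear in the masses of the light vertices. The extreme points of $\{0\le\mu\le1/\kappa,\ \sum\mu\le1\}$ are $1/\kappa$ times indicators of sets of size at most $\kappa$, to which \eqref{eq:sparse} applies. Data processing for relative entropy now gives
\[
\pi_i\log(\kappa/2t)\le I(\hat A;\hat B)+1\le k(2\gamma+2)+1 .
\]
Our parameters satisfy $\log(\kappa/2t)\ge kd^2/2\ge\gamma[k(2\gamma+2)+1]$. Therefore $\gamma\pi_i\le1$.

Let $P_1$ be the set of $i\in D_1\cap D_2$ for which $X_i$ is on the list of $B_i$, and let $P_2$ be the set for which it is on the list of $A_i$. Let $\Theta$ record $P_1$, $P_2$ and the positions in the lists, so that $H(\Theta)\le k\log(8t+1)$. The variable
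\[
C=(D_1,D_2,\Theta,A_{P_1},B_{P_2})
\]
is a function of $(\hat A,\Theta)$, and also of $(\hat B,\Theta)$. Hence $H(C)\le I(\hat A;\hat B)+2H(\Theta)$. Moreover,
\[
h(\hat Y)\le H(C)+a\,\E|D_1\setminus P_1|,\qquad h(\hat Z)\le H(C)+b\,\E|D_2\setminus P_2| .
\]
An index $i$ lies in both $D_1\setminus P_1$ and $D_2\setminus P_2$ with probability $\pi_i$. So $\Gamma\le2H(\Theta)+\gamma(k+\sum_i\pi_i)$, which proves \eqref{eq:gam}.

As in \cite{ggny14}, bound the minimum in Marton's sum rate by a weighted average. Applying \eqref{eq:red} and \eqref{eq:gam} for each value of $W$ gives
\begin{align}
&\alpha I(W;Y^k)+\bar\alpha I(W;Z^k)+I(U;Y^k|W)+I(V;Z^k|W)-I(U;V|W)\nonumber\\
&\qquad\le\alpha h(Y^k)+\bar\alpha h(Z^k)+k[\gamma+9+2\log(8t+1)]\nonumber\\
&\qquad\le k\,[a+b-\gamma+6\log d+2\log k+22].\label{eq:wsr}
\end{align}
This completes the proof.
\end{proof}

The channel above depends on $k$. Adding one input letter removes this dependence. The device has a zero-error analogue \cite{guw90}, and the computation for sums of channels is that of \cite{gln26}.

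\begin{corollary}
There is a broadcast channel with $SR(\cM_k)<SR(\cC)$ for every $k$.
\end{corollary}

\begin{proof}
Take the symmetric channel of Theorem \ref{th:in} with $a=b=256$ and $k=1$, and let $C_0\ge510$ be its sum capacity. Let $\sigma_n$ be the supremum of the left side of \eqref{eq:wsr} for $n$ letters, where now $\alpha=1/2$ and $\sigma_0=0$. By \eqref{eq:wsr}, $\sigma_1\le460<C_0$. Mixing any distribution equally with its mirror image, and including the coin in $W$, shows that $\sigma_n\le nC_0$.

Add an idle input that both receivers recognize without error. The positions of the idle letters can carry an extra message. So the new sum capacity is at least
\[
\max_\lambda\,[H(\lambda)+\lambda C_0]=\log(1+2^{C_0}),
\]
where $H(\lambda)$ is the binary entropy function.

For $k$ letters of the new channel, let $\Pi$ be the set of non-idle positions. It is a function of each output. By the chain rule, the left side of \eqref{eq:wsr} equals $I(U,V,W;\Pi)$ plus the same expression conditioned on $\Pi$. It is therefore at most
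\[
H(\Pi)+\E\sigma_{|\Pi|}\le\log\sum_{n=0}^k\binom kn2^{\sigma_n}<k\log(1+2^{C_0}).\qedhere
\]
\end{proof}

\subsection{A converse for graphs without 4-cycles}

For $q$ a power of 2, the {\em plane over $\F_q$} is the graph on $\cA=\cB=\F_q^2$ that joins $(x_1,x_2)$ to $(y_1,y_2)$ when $x_2+y_2=x_1y_1$. It is $q$-regular and has no 4-cycle.

\begin{theorem}\label{th:out}
If $E$ has no 4-cycle, then the graph channel satisfies
\[
SR(\cC)\le a+b-\gamma+9 .
\]
If $E$ is the plane over $\F_q$ with $q\ge2^{a+b}$, then nevertheless $(a-1,b-1)\in\cR$.
\end{theorem}

\begin{proof}
We begin with the second claim. Take a uniform edge, with $U=A$ and $V=B$. Given $B$, the vertex $A$ is uniform on $q$ values. The collision estimate gives
\begin{equation}\label{eq:hash}
I(X;Y|B)\ge-\log(2^{-a}+1/q)\ge a-1 .
\end{equation}
Likewise $I(X;Z|A)\ge b-1$. Since $I(A;Y)=I(X;Y)\ge I(X;Y|B)$, and similarly for $Z$, all constraints of Bound \ref{b:uv} hold.

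For the converse, the idea is that two different neighbours of a vertex determine it.\footnote{Taking a conditionally independent copy is the device of Zhang and Yeung \cite{zhy98}. For earlier uses of point--line pairs in the study of information inequalities, see \cite{kar13}.} By symmetry assume $\alpha\ge1/2$. Apply Lemma \ref{le:red} to a code, with $U=M_1$ and $V=M_2$. By Fano's inequality,
\[
n(R_1+R_2)\le n(a+b-2\gamma)+\Gamma+8n+o(n).
\]
It suffices to prove $\Gamma\le n(\gamma+1)$.

Let $\hat B'$ be a conditionally independent copy of $\hat B$ given $\hat A$, independent of the maps. It carries the same sets $D_1,D_2$. Put $\iota=I(\hat A;\hat B)=I(\hat A;\hat B')$ and $\iota'=I(\hat B;\hat B')$. Then
\[
I(\hat A;\hat B|\hat B')=\iota-\iota'\ge0 .
\]
Split $D_1\cap D_2$ into $P_1=\{i:B_i\ne B_i'\}$ and $P_2=\{i:B_i=B_i'\}$. For $i\in P_1$, the vertex $A_i$ is the unique common neighbour of $B_i$ and $B_i'$. Thus $(P_1,A_{P_1})$ is a function of $(\hat B,\hat B')$. It is also a function of $(\hat A,P_1)$, so
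\[
H(P_1,A_{P_1}|\hat B')\le I(\hat A,P_1;\hat B|\hat B')\le\iota-\iota'+n .
\]
Consequently,
\begin{align*}
h(\hat Y)&\le\iota+h(\hat Y|\hat B')\le2\iota-\iota'+n+a\,\E|D_1\setminus P_1|,\\
h(\hat Z)&\le\iota'+h(\hat Z|\hat B')\le\iota'+n+b\,\E|D_2\setminus P_2| .
\end{align*}
The second line uses that $\hat B'$ and $P_1$ determine $B_{P_2}$. The sets $D_1\setminus P_1$ and $D_2\setminus P_2$ are disjoint. Hence
\[
\Gamma\le(\alpha-\bar\alpha)(\iota'-\iota)+n+\gamma n\le n(\gamma+1).\qedhere
\]
\end{proof}

\section{On outer bounds with auxiliary receivers}\label{se:aux}

We now show that the converse of Theorem \ref{th:out} also improves on the following bound. We quote it from \cite{gln26}, with the common rate set to zero.

\begin{bound}[Gohari--Nair {\cite[Theorem 8]{gn22}}]\label{b:aux}
Let $(R_1,R_2)\in\cC$. For every $p(g,k|x,y,z)$ there is a distribution $p(x)p(u,v,w|x)p(u^\dagger,v^\dagger,w^\dagger|x)$ such that
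\begin{align*}
R_1&\le I(U^\dagger,W^\dagger;G)+I(U,W;Y|G),\\
R_1&\le m_Z+I(U^\dagger;G|W^\dagger,K)+I(U;Y|W,G),\\
R_2&\le I(V,W;K)+I(V^\dagger,W^\dagger;Z|K),\\
R_2&\le m_Y+I(V;K|W,G)+I(V^\dagger;Z|W^\dagger,K),\\
R_1+R_2&\le\min\{m_Y,m_Z\}+\min\{s_1+s_1^\dagger,\ s_1+s_2^\dagger,\ s_2+s_2^\dagger\},
\end{align*}
where
\begin{align*}
m_Y&=I(W^\dagger,K;G)+I(W;Y|G),& m_Z&=I(W,G;K)+I(W^\dagger;Z|K),\\
s_1&=I(U;Y|W,G)+I(X;K|U,W,G),& s_1^\dagger&=I(U^\dagger;G|W^\dagger,K)+I(X;Z|U^\dagger,W^\dagger,K),\\
s_2&=I(V;K|W,G)+I(X;Y|V,W,G),& s_2^\dagger&=I(V^\dagger;Z|W^\dagger,K)+I(X;G|V^\dagger,W^\dagger,K).
\end{align*}
The set of pairs meeting this condition is $\cR_{\rm aux}$, and $\cR_{\rm aux}\subseteq\cR$.
\end{bound}

\subsection{The relations behind the bound}

A {\em receiver} is any channel with input $X$. Write $N\preceq J$ if $N$ is a degraded version of $J$. In that case $I(X;J|\Omega)-I(X;N|\Omega)$ is nonnegative, and does not increase when the auxiliary $\Omega$ is refined.

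{\em Definition:} A pair $(R_1,R_2)$ is {\em $r$-consistent} if some $p(x)$ has the following property. Take any list made of the constant receiver, $Y$, $Z$ and $r$ other receivers. Then there are nonnegative numbers $c_0(J),c_1(J),c_2(J)$ for each $J$ in the list, and auxiliaries $\Omega_0=W$, $\Omega_1=(U,W)$, $\Omega_2=(V,W)$ for each pair $J,K$ in the list, such that for $\ell=0,1,2$:
\begin{itemize}
\item[(C1)] $\max\{c_1(J),c_2(J)\}\le c_0(J)\le\min\{I(X;J),\,c_1(J)+c_2(J)\}$, $c_1(J)\le R_2$ and $c_2(J)\le R_1$;
\item[(C2)] $c_0(Y)-c_1(Y)=R_1$ and $c_0(Z)-c_2(Z)=R_2$;
\item[(C3)] $c_\ell(J)-c_\ell(K)=I(X;J|\Omega_\ell)-I(X;K|\Omega_\ell)$;
\item[(C4)] $c_\ell(N')-c_\ell(N)\ge I(X;N'|\Omega_\ell)-I(X;N|\Omega_\ell)$ for all listed $N,N'$ such that $N\preceq J,K,N'$ and either $N'\preceq J$ or $N'\preceq K$.
\end{itemize}

These are the relations that the method of \cite{gn22} extracts from a code, up to Fano terms. There $nc_0(J)=I(X^n;J^n)$, $nc_\ell(J)=I(X^n;J^n|M_\ell)$ for $\ell=1,2$, $U=M_1$, $V=M_2$, and $W=(i,J^{i-1},K_{i+1}^n)$ for a uniform index $i$.

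\begin{lemma}\label{le:cons}
Every $5$-consistent pair lies in $\cR_{\rm aux}$.
\end{lemma}

\begin{proof}
List $G$, $K$ and the joint receivers $YG$, $GK$, $ZK$. Take $\Omega_\ell$ from the pair $(YG,GK)$ and $\Omega_\ell^\dagger$ from the pair $(GK,ZK)$. Put $\eta=I(G;K|X)$ and
\[
y_\ell=I(X;Y|\Omega_\ell,G),\quad k_\ell=I(X;K|\Omega_\ell,G),\quad g_\ell=I(X;G|\Omega^\dagger_\ell,K),\quad z_\ell=I(X;Z|\Omega^\dagger_\ell,K).
\]
By (C3),
\[
\tau_\ell:=c_\ell(YG)-y_\ell-g_\ell=c_\ell(GK)-k_\ell-g_\ell=c_\ell(ZK)-k_\ell-z_\ell .
\]
By (C4), $y_\ell\le c_\ell(YG)-c_\ell(G)$ and $I(X;G|\Omega_\ell^\dagger)\le c_\ell(G)$. Since $g_\ell\le I(X;G|\Omega_\ell^\dagger)+\eta$, this gives $\tau_\ell+\eta\ge0$. By (C1),
\[
m_Y=I(X;YG)+\eta-y_0-g_0\ge\tau_0+\eta ,
\]
and likewise $m_Z\ge\tau_0+\eta$. By (C2) and (C3) for the pairs $(YG,Y)$ and $(ZK,Z)$,
\[
\rho_1:=c_0(YG)-c_1(YG)\ge R_1,\qquad \rho_2:=c_0(ZK)-c_2(ZK)\ge R_2 .
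\]

The right side of the first constraint of Bound \ref{b:aux} is $I(X;YG)-I(X;G|\Omega_1^\dagger)-y_1\ge\rho_1$. The right side of the second is
\[
m_Z+(y_0+g_0)-(y_1+g_1)\ge\rho_1+\tau_1+\eta\ge\rho_1 .
\]
For the sum rate, (C1) gives
\begin{align*}
\tau_0+s_1+s_1^\dagger&=\rho_1+c_1(ZK)\ge\rho_1+\rho_2,\\
\tau_0+s_1+s_2^\dagger&=\rho_1+\rho_2+c_1(GK)+c_2(GK)-c_0(GK)\ge\rho_1+\rho_2 .
\end{align*}
The remaining constraints follow by symmetry.
\end{proof}

\subsection{An inequality for the plane}

\begin{lemma}\label{le:exp}
Let $X=(A,B)$ be a uniform edge of the plane over $\F_q$. Let $Q$ be a function of $X$ that takes each value on at most $\sqrt q$ edges. Then every receiver $J$ satisfies
\[
I(X;J|Q)\le I(X;J|A)+I(X;J|B)+2 .
\]
\end{lemma}

\begin{proof}
Let $M$ be the biadjacency matrix. Counting common neighbours gives $MM^{\sf T}=q\,{\rm Id}+\mathbf 1\mathbf 1^{\sf T}-\Delta$, where $\Delta$ is the positive semidefinite matrix indicating equal first coordinates. So the second singular value of $M$ is at most $\sqrt q$, and
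\begin{equation}\label{eq:mix}
\E[\phi(A)\psi(B)]\le\E\phi\,\E\psi+q^{-1/2}(\E\phi^2\,\E\psi^2)^{1/2}.
\end{equation}
For an output $j$, write $f,f_A,f_B,f_Q,\mu$ for $p(j|X),p(j|A),p(j|B),p(j|Q),p(j)$. Put $u=\mu+f_A/\sqrt q$ and $v=\mu+f_B/\sqrt q$. With expectations over $(X,J)$,
\[
I(X;J|Q)-I(X;J|A)-I(X;J|B)=\E\log\frac{f_Af_B}{f\sqrt{uv}}+\frac12\E\log\frac u{f_Q}+\frac12\E\log\frac v{f_Q}.
\]
By Jensen's inequality, it suffices to show that each of the three ratios has mean at most 2.

Since $f\le\sqrt q f_Q$, we have $\E[u/f_Q]\le\E[\mu/f_Q]+\E[f_A/f]\le2$. The same holds for $v$. For the first ratio, fix $j$ and set $\phi=f_A/\sqrt u$ and $\psi=f_B/\sqrt v$. Under the law of $X$, both have mean at most $\sqrt\mu$ and second moment at most $\sqrt q\,\mu$. By \eqref{eq:mix}, $\E[\phi\psi]\le2\mu$. Summing over $j$ (or integrating, for a general output alphabet) finishes the proof.
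\end{proof}

\subsection{Evaluating the outer bound for the plane}

\begin{theorem}\label{th:aux}
For all integers $a,b\ge7$ and $r\ge0$, there is a $q$ such that $(a-4,b-4)$ is $r$-consistent for the graph channel of the plane over $\F_q$. In particular, there is a channel with
\[
(a-4,b-4)\in\cR_{\rm aux}\qquad\text{and}\qquad SR(\cC)\le a+b-\gamma+9 .
\]
\end{theorem}

\begin{proof}
The last assertion follows from the first, Lemma \ref{le:cons} and Theorem \ref{th:out}. The idea for the first is to pass to a subplane on which every listed receiver either learns a great deal or nearly satisfies $I(X;J)\le I(X;J|A)+I(X;J|B)$. Put
\[
R_1=a-4,\quad R_2=b-4,\quad d=a+b,\quad \Lambda=(r+1)d^2,\quad L=(r+2)\Lambda+1 .
\]

{\em Nested subplanes.} Let $q_1=2^d$, $q_{\nu+1}=q_\nu^6$ and $q=q_L$. Let $X$ be a uniform edge. For $\xi,\upsilon,\zeta\in\F_q$, the maps
\[
(x_1,x_2)\mapsto(x_1+\xi,\ x_2+\upsilon x_1+\zeta),\qquad (y_1,y_2)\mapsto(y_1+\upsilon,\ y_2+\xi y_1+\xi\upsilon+\zeta)
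\]
form a group of automorphisms that acts simply transitively on the edges. Those with parameters in $\F_{q_\nu}$ form a subgroup. Its left cosets partition the edges into copies of the plane over $\F_{q_\nu}$, each with $q_\nu^3$ edges. Let $Q_\nu$ be the copy containing $X$. These partitions are nested.

Fix a list of receivers. The sum $\sum_J\min\{I(X;J|Q_\nu),\Lambda\}$ is nondecreasing in $\nu$ and lies in $[0,(r+2)\Lambda]$. So for some $\nu\ge2$ it grows by at most 1 from $\nu-1$ to $\nu$. Put $Q=Q_\nu$ and $j_0(J)=I(X;J|Q)$.

One of the intervals $(id^2,(i+1)d^2]$, $1\le i\le r+1$, contains none of the values $j_0(J)$. Call $J$ {\em weak} if $j_0(J)$ is below that interval, and {\em strong} otherwise. Note that $Y$ and $Z$ are weak, and so is any listed degraded version of a weak receiver.

Let $A',B'$ be $A,B$ independently erased with probability $1/d$. Put $j_1(J)=I(X;J|Q,A')$ and $j_2(J)=I(X;J|Q,B')$. For weak $J$, the choice of $\nu$ and Lemma \ref{le:exp}, applied within each copy, give
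\begin{equation}\label{eq:weak}
j_0(J)\le I(X;J|Q_{\nu-1})+1\le j_1(J)+j_2(J)+3 .
\end{equation}

{\em The numbers $c_\ell$.} For strong $J$, set $(c_0,c_1,c_2)=(R_1+R_2,R_2,R_1)$. We call these the maximal values. For weak $J$, set
\begin{align*}
c_1&=\min\{j_0,\ 2+j_1,\ R_2\},\qquad c_2=\min\{j_0,\ 2+j_2,\ R_1\},\\
c_0&=\min\{j_0,\ R_1+2+j_1,\ R_2+2+j_2,\ R_1+R_2\}.
\end{align*}
By \eqref{eq:weak}, $c_0=\min\{j_0,c_1+c_2\}$ for weak $J$. Thus (C1) holds for all $J$. For $Y$ we have $j_1\le1$, and $j_0\ge j_2\ge a-1$ as in \eqref{eq:hash}. So $c_1(Y)=2+j_1$, $c_2(Y)=R_1$ and $c_0(Y)=R_1+2+j_1$. The same argument applies to $Z$, proving (C2).

Each $c_\ell$ is monotone under degradation. Moreover, if $N\preceq N'$ and $c_\ell(N')$ is not maximal, then
\begin{equation}\label{eq:slope}
c_\ell(N')-c_\ell(N)\ge[j_0(N')-j_0(N)]/d .
\end{equation}
This holds because the term attaining the minimum for $N'$ contains $j_0$, $j_1$ or $j_2$, and the erasures give $j_0$ weight $1/d$ in each of $j_1,j_2$. It remains to verify (C3) and (C4) in three cases.

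{\em Two strong receivers.} Take $\Omega_\ell=X$. Then (C3) is immediate, and (C4) is monotonicity.

{\em $J$ strong and $K$ weak.} Put
\[
\theta_\ell=\frac{c_\ell(J)-c_\ell(K)}{j_0(J)-j_0(K)}\in[0,1/d].
\]
By (C1), $\theta_0\ge\theta_1,\theta_2$. With $\Theta$ independent and uniform on $[0,1]$, let $\Omega_\ell=(\Theta,Q)$ if $\Theta\le\theta_\ell$, and $\Omega_\ell=(\Theta,X)$ otherwise. Here and below, $\Theta$ can be quantized to finitely many values. Both $\Omega_1$ and $\Omega_2$ refine $\Omega_0$, and $I(X;N|\Omega_\ell)=\theta_\ell j_0(N)$ for every $N$. This gives (C3).

If $c_\ell(N')$ is not maximal, (C4) follows from \eqref{eq:slope}. If it is maximal, then
\begin{align*}
\theta_\ell[j_0(N')-j_0(N)]&\le\theta_\ell[j_0(J)-j_0(K)]+\theta_\ell[j_0(K)-j_0(N)]\\
&\le[c_\ell(J)-c_\ell(K)]+[c_\ell(K)-c_\ell(N)]=c_\ell(N')-c_\ell(N).
\end{align*}
The second inequality uses \eqref{eq:slope}, unless $c_\ell(K)$ is maximal, in which case $\theta_\ell=0$.

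{\em Two weak receivers.} Order four labels as a lattice, $\emptyset<A',B'<X$. Each term in the minimum defining $c_\ell(J)$ has the form
\[
f_J(\omega)=\text{constant}+I(X;J|Q,\omega).
\]
The label $\omega$ ranges over the whole lattice for $\ell=0$, over $\{\emptyset,A',X\}$ for $\ell=1$, and over $\{\emptyset,B',X\}$ for $\ell=2$. By \eqref{eq:weak}, each $f_J$ is submodular.

For $\theta\in[0,1]$, interpolate $(j_0,j_1,j_2)$ linearly from $K$ to $J$, and let $c_\ell^\theta=\min(\theta f_J+\bar\theta f_K)$. Inequality \eqref{eq:weak} persists, so $c_0^\theta\le c_1^\theta+c_2^\theta$. Choose a minimizer $\omega_0(\theta)$ for $\ell=0$. The last inequality lets us choose minimizers $\omega_1(\theta),\omega_2(\theta)\ge\omega_0(\theta)$:
\begin{itemize}
\item if $\omega_0=A'$, then $(A',X)$ are minimizers;
\item if $\omega_0=B'$, then $(X,B')$ are minimizers;
\item if $\omega_0=X$, then $(X,X)$ are minimizers;
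\item if $\omega_0=\emptyset$, any minimizers will do.
\end{itemize}
These choices can be made piecewise constant in $\theta$. Set $\Omega_\ell=(\Theta,Q,\omega_\ell(\Theta))$, with $\Theta$ independent and uniform. The derivative of $c_\ell^\theta$ is $(f_J-f_K)(\omega_\ell(\theta))$ almost everywhere. Integrating gives (C3).

For (C4) we use the usual monotonicity argument for submodular minimizers \cite{top78}. By symmetry assume $N'\preceq J$. Put $f=\theta f_J+\bar\theta f_K$ and $g=\theta f_{N'}+\bar\theta f_N$. Let $\omega=\omega_\ell(\theta)$, and let $\omega'$ minimize $g$. Since $f-g$ is nonincreasing on the lattice,
\[
g(\omega\vee\omega')-g(\omega)\ge f(\omega\vee\omega')-f(\omega)\ge0 .
\]
Submodularity of $g$ then shows that $\omega\wedge\omega'$ also minimizes $g$. Since $f_{N'}-f_N$ is nonincreasing too, for almost every $\theta$ we have
\[
(f_{N'}-f_N)(\omega)\le(f_{N'}-f_N)(\omega\wedge\omega')=\frac{\rm d}{{\rm d}\theta}\min(\theta f_{N'}+\bar\theta f_N).
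\]
Integrating over $\theta$ gives (C4).
\end{proof}

\begin{remark}
Theorem \ref{th:aux} applies to any outer bound whose constraints follow from (C1)--(C4) with a fixed number of auxiliary receivers. We have verified this implication here only for Bound \ref{b:aux}, and not for the variants in \cite[Theorem 7]{gn22} and \cite{gln2}.
\end{remark}

\section{Conclusion}

The inner and outer bounds compared in \cite{naw08} never differ by more than a factor $4/3$, and either one can be responsible for essentially all of this gap. On the channels of Theorems \ref{th:in} and \ref{th:out}, up to lower-order terms, the outer bound is the rectangle $[0,a]\times[0,b]$ and Marton's region is \eqref{eq:poly}. The capacity region is the rectangle in the first case and \eqref{eq:poly} in the second. Neither a fixed number of letters in the inner bound nor the auxiliary receivers of Bound \ref{b:aux} improve the worst case.

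Our examples need large alphabets, and the new converse is specific to graph channels. The capacity of the binary skew-symmetric channel studied in \cite{naw08}, and a computable description of $\cC$ in general, are not settled here.

\end{document}
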